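\documentclass{birkjour}

\usepackage{amssymb,amsmath,amsthm,mathtools}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[The Lipschitz structure of $\ell_1$]{The space $\ell_1$ is not determined\\ by its Lipschitz structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an infinite-dimensional real Banach space is Lipschitz isomorphic to $\ell_1$ exactly when it is linearly isomorphic to a locally complemented subspace of $\ell_1$. In particular, the kernel of a quotient map from $\ell_1$ onto $L_1$ is Lipschitz isomorphic to $\ell_1$, which settles the Lipschitz rigidity problem for $\ell_1$ in the negative. Differentiation and invariant means identify the class of spaces. The isomorphism is then obtained by parametrizing one space of sequences from each of its two ends.
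\end{abstract}

\maketitle

\section{Introduction}

The question of how much linear structure can be read off the metric of a Banach space goes back to the theorem of Mazur and Ulam on isometries. For Lipschitz maps, its study took shape with the use of invariant means by Lindenstrauss \cite{L64} and of weak$^*$ derivatives by Heinrich and Mankiewicz \cite{HM}. Accounts of the resulting theory can be found in \cite{BL,GLZ,BaLa}.

All Banach spaces below are real, and subspaces are closed. Two metric spaces $M$ and $N$ are \emph{Lipschitz isomorphic}, written $M\sim N$, if there is a bi-Lipschitz bijection between them. A Banach space $X$ is \emph{determined by its Lipschitz structure} if every Banach space $Y\sim X$ is linearly isomorphic to $X$. A subspace $X$ of $Z$ is \emph{locally complemented} if the inclusion $X\to X^{**}$ extends to a bounded linear operator on $Z$, or equivalently, if $X^\perp$ is complemented in $Z^*$.

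A long-standing problem asks whether $\ell_1$ is determined by its Lipschitz structure. See \cite[Problems 15 and 16]{GLZ}, and \cite{BGLMPS} for a recent statement. We recall what is known, first in general and then for $\ell_1$.

\subsubsection*{General spaces}

The spaces $\ell_p$ and $L_p$, $1<p<\infty$, are determined by their Lipschitz structure \cite{HM}, and so is $c_0$ \cite{GKL}. Aharoni and Lindenstrauss \cite{AL} found nonseparable spaces which are not. Separable examples were obtained only recently by OpenAI \cite{OAI1,OAI2}, and Tanaka \cite{Tanaka} gave a pair at Lipschitz distance one. In each of these pairs at least one space contains $c_0$. Hence both fail the Radon--Nikod\'ym property (RNP), and neither is a separable dual.

\subsubsection*{The space $\ell_1$}

If $X\sim\ell_1$, then $X$ embeds linearly into $\ell_1$ and is an $\mathcal L_1$-space. It is isomorphic to $\ell_1$ as soon as it is complemented in its bidual, see \cite{HM,JMS} and \cite[Corollary 7.7]{BL}. This last condition would be automatic if the Lipschitz-free space over $\ell_1$ were complemented in its bidual. C\'uth and Kalenda \cite{CK} have shown that it is not, which closes that route and leaves the problem open.

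Here we solve the problem and describe all the counterexamples.
\begin{quote}
\emph{An infinite-dimensional Banach space is Lipschitz isomorphic to $\ell_1$ if and only if it is linearly isomorphic to a locally complemented subspace of $\ell_1$.}
\end{quote}
This is Theorem \ref{thm:main}. The class contains continuum many isomorphism types, among them the kernel of a quotient map $\ell_1\to L_1$. Thus Lipschitz isomorphic spaces need not be isomorphic even when both are separable and have the RNP. Moreover, being isomorphic to a dual space is not a Lipschitz invariant, and $L_1$ is not determined by its Lipschitz structure either.

Our starting point is the scheme used by P\'erez-Hern\'andez \cite[Section 3]{PH} to compare Lipschitz and linear numerical indices. One differentiates along a subspace, takes a weak$^*$ limit of difference quotients on the whole space, and applies two invariant means. In Section \ref{sec:retracts} this turns a Lipschitz factorization through $\ell_1$ into a locally complemented embedding, an implication which is essentially in \cite{L64,HM}. What is new is that nothing is lost in this linearization. The linear data give back a Lipschitz retraction onto the embedded copy of $X$, and the retraction can be upgraded to an equivalence $X\times\ell_1\sim\ell_1$ (Section \ref{sec:main}). The last statement is a Lipschitz counterpart of Toru\'nczyk's theorem that absolute retracts are topological factors of normed spaces \cite{Tor}, which suggested our approach. The tools that keep the Lipschitz constants bounded are built in Sections \ref{sec:ball} and \ref{sec:charts}.

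We write $E=\ell_1$, $B$ for its closed unit ball, $B(y,r)=y+rB$ and $\R_+=[0,\infty)$. Products carry the sum metric, and sequences of vectors the $\ell_1$-norm. When primed and unprimed data are compared, $\Delta a$ stands for $a-a'$. We often use that, if $|a|\le\theta h$ and $\|\xi'\|\le Ch'$, then
\begin{equation}\label{eq:quot}
\Big\|\frac ah\,\xi-\frac{a'}{h'}\,\xi'\Big\|\le\theta\|\Delta\xi\|+C\big(|\Delta a|+\theta|\Delta h|\big),
\end{equation}
where a term with zero denominator is read as $0$. For instance, the \emph{radial normalization} $x\mapsto\|x\|Ux/\|Ux\|$ of a linear isomorphism $U$ is a Lipschitz isomorphism between the unit balls.

\section{Lipschitz retracts of $\ell_1$}\label{sec:retracts}

The goal of this section is the following statement.

\begin{thm}\label{thm:retract}
\textup{(a)} Let $X$ be a Banach space, and let $f:X\to E$ and $g:E\to X$ be Lipschitz maps with $g\circ f=\Id_X$. Then $X$ is isomorphic to a locally complemented subspace of $E$.

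\textup{(b)} Every locally complemented subspace of $E$ is a Lipschitz retract of $E$.
\end{thm}

We need a way to select the end of a sequence. Let $a=(a_k)$ be a sequence in a normed space, indexed by $\mathbb N$ or $\Z$, with finite tails $\rho_k=\sum_{j\ge k}\|a_j\|$. For $r\ge0$, let $T_ra$ be the sequence whose $k$th term is the nonnegative multiple of $a_k$ of norm
\[ \omega_k=\min\{\rho_k,r\}-\min\{\rho_{k+1},r\}. \]
Thus $T_ra$ consists of the last $r$ units of mass of $a$.

\begin{lem}\label{lem:tail}
$\|T_ra-T_{r'}a'\|\le4\|\Delta a\|+|\Delta r|$.
\end{lem}

\begin{proof}
Raising $r$ by $\delta$ lowers no $\omega_k$, and raises their sum by at most $\delta$. Raising one norm $\|a_i\|$ by $\delta$ raises $\omega_i$ by at most $\delta$, raises no other $\omega_k$, and does not lower their sum. So it moves $\omega$ by at most $2\delta$. Changing one term at a time and using Fatou's lemma, we get $\|\Delta\omega\|\le2\|\Delta a\|+|\Delta r|$. Since $\omega_k\le\|a_k\|$, the $k$th terms of the two sequences differ by at most $|\Delta\omega_k|+2\|\Delta a_k\|$.
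\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:retract}]
(a) The space $X$ is separable and $E$ has the RNP. Hence $f$ is Gateaux differentiable almost everywhere for any nondegenerate Gaussian measure \cite[Theorem 6.42]{BL}. After translations, $f(0)=0$ and $f$ has a derivative $J$ at $0$. Then $g(tJx)/t\to x$ as $t\to0$, so $J$ is an isomorphic embedding. Fix an ultrafilter $\mathcal U$ on $(0,1)$ converging to $0$, and put
\[ F(z)=w^*\text{-}\lim_{t,\mathcal U}\,g(tz)/t\in X^{**},\qquad z\in E. \]
This map is Lipschitz and $F(Jx)=x$. As in \cite[Theorem 7.2]{BL} and \cite[Corollary 3.4]{PH}, take $X^{**}$-valued invariant means $\mu$ on $X$ and $\nu$ on $E$, and set
\[ G(z)=\mu\big(x\mapsto F(z+Jx)-x\big),\qquad P(z)=\nu\big(y\mapsto G(z+y)-G(y)\big). \]
Both maps are Lipschitz. Invariance of $\mu$ gives $G(z+Jx)=G(z)+x$, so $PJx=x$. Invariance of $\nu$ makes $P$ additive, hence linear.

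(b) Let $P:E\to X^{**}\subset E^{**}$ be an operator extending the inclusion of $X$. Let $Q:E\to E/X$ be the quotient map, and put $q(z)=\|Qz\|$. If $F\subset E/X$ is finite-dimensional and $\sigma:F\to E$ is any linear lifting, then $\|\sigma-P\sigma\|\le1+\|P\|$. Since $\mathcal L(F,E)^{**}=\mathcal L(F,E^{**})$, the Hahn--Banach theorem gives $\dist(\sigma,\mathcal L(F,X))\le1+\|P\|$. So $F$ has a linear lifting of norm at most $\lambda=2+\|P\|$.

Let $\pi_n$ be the projection onto the first $n$ coordinates, and let $\sigma_n$ be such a lifting of $Q\pi_nE$. The operators $S_n=\sigma_nQ\pi_n+\Id-\pi_n$ satisfy
\begin{equation}\label{eq:Sn}
QS_n=Q,\qquad \|S_nz\|\le\lambda q(z)+(\lambda+1)\|z-\pi_nz\|.
\end{equation}
For $z\notin X$, the numbers $\nu_n(z)=|(T_{q(z)}z)_n|/q(z)$ sum to $1$, and $\nu_n(z)>0$ implies $\|z-\pi_nz\|<q(z)$. Put $S(z)=\sum_n\nu_n(z)S_nz$, and $S=0$ on $X$. Then $QS=Q$ and $\|S(z)\|\le(2\lambda+1)q(z)$.

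The last bound gives a Lipschitz estimate for $S$ when $\|\Delta z\|\ge q(z)/2$. Otherwise, Lemma \ref{lem:tail} gives $\|\Delta\nu\|\le6\|\Delta z\|/q(z)$, and \eqref{eq:Sn} gives $\|S_nz\|\le(3\lambda+2)q(z)$ whenever $\Delta\nu_n\ne0$. Hence
\[ \|S(z)-S(z')\|\le\big(6(3\lambda+2)+\sup\nolimits_n\|S_n\|\big)\|\Delta z\|. \]
Therefore $\Id-S$ is a Lipschitz retraction onto $X$.
\end{proof}

\section{The unit ball of $\ell_1$}\label{sec:ball}

We now show that the ball is a Lipschitz factor of the space.

\begin{thm}\label{thm:ball}
$B\times E\sim E$.
\end{thm}

We start with the half-line. The argument reads Lindley's queueing recursion \cite{Lindley} in both directions of time, and it is the model for Section \ref{sec:main}.

\begin{lem}\label{lem:half}
There is a positively homogeneous Lipschitz isomorphism from $E$ onto $\R_+\times E$.
\end{lem}

\begin{proof}
Consider the real sequences $(z_n)_{n\ge0}$ that are eventually equal to some $x\ge0$, and put
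\[ a_0=z_0,\qquad a_n=z_n-z_{n-1}^+,\qquad b_n=z_{n-1}-z_n^+\qquad(n\ge1). \]
The maps $z\mapsto a$ and $z\mapsto(x,b)$ are bijections onto $c_{00}$ and $\R_+\times c_{00}$. We have $|\Delta z_n|=|\Delta z_n^+|+|\Delta z_n^-|$. Summing the inequalities $|\Delta z_n|\le|\Delta z_{n-1}^+|+|\Delta a_n|$, and likewise $|\Delta z_{n-1}|\le|\Delta z_n^+|+|\Delta b_n|$, gives
\[ |\Delta x|+\|\Delta z^-\|\le\|\Delta a\|,\qquad |\Delta z_0^+|+\|\Delta z^-\|\le|\Delta x|+\|\Delta b\|. \]
As $a_n+b_n=-z_n^--z_{n-1}^-$, the bijection $a\mapsto(x,b)$ is bi-Lipschitz. It extends to the completions.
\end{proof}

The plan is to cut a copy of $E$ into two isometric halves. One half will be equivalent to the whole space, and the other will have $B$ as a factor.

Fix a unit vector $e\in E$, and put $e_k=e$ for $k\le0$ and $e_k=0$ for $k>0$. The affine space
\[ A=\Big\{w\in E^{\Z}:\sum\nolimits_k\|w_k-e_k\|<\infty\Big\} \]
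is isometric to $E$ and invariant under the shift. Write $w=a+m$, where $a$ is supported on the even indices and $m$ on the odd ones. The tails $\alpha_k=\sum_{j\ge k}\|a_j\|$ and $\mu_k=\sum_{j\ge k}\|m_j\|$ decrease from $\infty$ to $0$. With $1/0=\infty$, define
\[ n(w)=\min_k\,\max\Big\{\frac{\alpha_k}3,\ \frac1{(\mu_k-2)^+}\Big\}\in(0,\infty). \]
Then
\begin{equation}\label{eq:halves}
\{n\le1\}=\{\exists k:\alpha_k\le3\le\mu_k\},\qquad\{n\ge1\}=\{\exists k:\mu_k\le3\le\alpha_k\}.
\end{equation}
The first equality is the definition. In the second, $\supset$ follows from monotonicity. For $\subset$, take the largest $k$ with $\alpha_k\ge3$. It is even, and $n\ge1$ forces $\mu_k=\mu_{k+1}\le3$. By \eqref{eq:halves}, the shift is an isometry between the two halves.

Put $\chi_k=\min\{1,(2-\mu_k)^+\}$ and $\nu_k=\|(T_1m)_{k-1}\|$. Then $\nu$ is a probability vector carried by even indices at which $\chi_k=1$. Writing $\nu\otimes u=(\nu_ku)_k$, set
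\[ y=\sum\nolimits_k\chi_ka_k\in E,\qquad w^\perp=w-\nu\otimes y,\qquad n^\perp=n(w^\perp). \]
Adding $\nu\otimes u$ to $w$ adds $u$ to $y$ and does not change $m$ or $w^\perp$. If $\chi_k>0$, then $k$ exceeds any index at which the minimum defining $n$ is attained, so $\alpha_k\le3n$. It follows that
\begin{equation}\label{eq:ny}
\|y\|\le3n,\qquad|n-n^\perp|\le\|y\|/3.
\end{equation}

If $n(w)\le C$ and $\|\Delta w\|\le1/(2C)$, then $n(w')\le n(w)+(1+2C^2)\|\Delta w\|$. So $n$ is continuous, and Lipschitz on each set $\{n\le C\}$. On such a set we also have $\|\Delta y\|\le\|\Delta a\|+3C\|\Delta m\|$, because the supports of $\chi$ and $\chi'$ are nested. By Lemma \ref{lem:tail}, the maps $w^\perp$ and $n^\perp$ are Lipschitz there too.

Let $y\mapsto(s,v)$ be the map of Lemma \ref{lem:half}, scaled so that $\gamma(y):=s+\|v\|\ge\|y\|$. Define
\[ n_1=\max\{\|y\|,n^\perp\},\qquad n_2=\max\{\gamma(y),\tfrac12\gamma(y)+n^\perp\}. \]

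\begin{lem}\label{lem:gauge}
For $i=1,2$ there is a Lipschitz isomorphism of $A$ that carries $\{n\le1\}$ onto $\{n_i\le1\}$ and $\{n\ge1\}$ onto $\{n_i\ge1\}$.
\end{lem}

\begin{proof}
For $\lambda>0$ and $n=n(w)$, put
\[ \lambda*w=w+(\lambda-1)T_{9n}a+(\lambda^{-1}-1)(T_{2+2/n}m-T_2m). \]
Each $w_k$ is multiplied by a positive scalar, and the tails become
\begin{equation}\label{eq:newtails}
\alpha_k+(\lambda-1)\min\{\alpha_k,9n\},\qquad\mu_k+(\lambda^{-1}-1)\min\{(\mu_k-2)^+,2/n\}.
\end{equation}
In particular $\chi$ and $\nu$ are unchanged, and $y$ becomes $\lambda y$.

Let $[x]_n$ be the point of $[n/2,2n]$ nearest to $x\in[0,\infty]$, and let $\alpha_k^\perp$ be the even tails of $w^\perp$. When $(w,n)$ is replaced by $(\lambda*w,\lambda n)$, each of
\[ [\alpha_k/3]_n,\qquad[1/(\mu_k-2)^+]_n,\qquad[\alpha_k^\perp/3]_n \]
is multiplied by $\lambda$. For the first two this follows from \eqref{eq:newtails}. For the third, if $\alpha_k\le9n$ then $\alpha_k^\perp$ itself is multiplied by $\lambda$. Otherwise, by \eqref{eq:ny}, it exceeds $6n$ before the change and $6\lambda n$ after it. Taking maxima and minima, we find that $n$ and $[n^\perp]_n$ are multiplied by $\lambda$. Now \eqref{eq:newtails} shows that $*$ is an action of the multiplicative group $(0,\infty)$.

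By \eqref{eq:ny} we have $n^\perp\le2n$, and $n^\perp<n/2$ implies $\|y\|>3n/2$. So $n_i$ does not change if $n^\perp$ is replaced by $[n^\perp]_n$. Hence $\kappa=n/n_i$ is constant on orbits, and by \eqref{eq:ny} it stays in a fixed interval $[1/C,C]$.

Let $\varphi_\kappa$ be the homeomorphism of $(0,\infty)$ that fixes every point outside $(1/(2C),2C)$, sends $1$ to $\kappa$, and is affine on the two remaining intervals. The map $w\mapsto(\varphi_\kappa(n)/n)*w$ matches the sets as required, and its inverse is obtained by using $\varphi_\kappa^{-1}$. Both maps are Lipschitz on $\{1/(3C)<n<3C\}$ by Lemma \ref{lem:tail}, and equal the identity where $n\notin[1/(2C),2C]$. These two open sets cover the convex set $A$, so both maps are Lipschitz.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ball}]
For $r\ge0$, define a map of $E$ in the coordinates $(s,v)$ by
\[ D_r(s,v)=\big(s+(r-\|v\|-s/2)^+,\,v\big). \]
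It is a bijection onto $\{\gamma\ge r\}$. A left inverse $D'_r$, defined on all of $E$, replaces $s$ by $(s-(2r-2\|v\|-s)^+)^+$. Both maps are jointly Lipschitz in $(r,s,v)$, and fix $y$ when $\gamma(y)\ge2r$.

Take $r=\min\{1,(2-2n^\perp)^+\}$, so that $\{n_2\ge1\}=\{\gamma(y)\ge r\}$. Then $w\mapsto w^\perp+\nu\otimes D_r(y)$ is a bijection of $A$ onto $\{n_2\ge1\}$, with left inverse $w\mapsto w^\perp+\nu\otimes D'_r(y)$. These maps are Lipschitz on $\{n<3\}$ and, by \eqref{eq:ny}, equal the identity on $\{n>2\}$. So they are Lipschitz on $A$. With Lemma \ref{lem:gauge} and \eqref{eq:halves} we obtain
\[ E\sim A\sim\{n_2\ge1\}\sim\{n\ge1\}\sim\{n\le1\}\sim\{n_1\le1\}\sim B\times F, \]
where $F=\{y=0,\ n\le1\}$ and the last map is $w\mapsto(y,w^\perp)$.

We finish with Pe\l czy\'nski's decomposition method. Give $B$ the base point $0$ and $F$ any base point. For a pointed space, let $\ell_1(\cdot)$ denote the sequences whose distances to the base point are summable. Then
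\[ E\sim\ell_1(B)\times\ell_1(F)\sim B\times\ell_1(B)\times\ell_1(F)\sim B\times E.\qedhere \]
\end{proof}

\section{Families of balls and intervals}\label{sec:charts}

Let $(F_p)_{p\in P}$ be subsets of a Banach space, indexed by a metric space $P$, and let $r:P\to\R_+$. A \emph{chart of size $r$} for this family is a Lipschitz isomorphism
\[ (p,u)\longmapsto\big(p,f(p,u),g(p,u)\big) \]
from $P\times E$ onto $\{(p,f,g):f\in F_p,\ g\in E\}$ such that $\|g(p,u)-u\|\le Cr(p)$ for some constant $C$. We call $g$ the \emph{remainder}. The result of this section is a chart for intervals that comes with a locally constant approximation of the parameter.

\begin{thm}\label{thm:gate}
The intervals $[0,\eta]$, indexed by $(y,\eta)\in E\times\R_+$, have a chart $(t^*,g)$ of size $\eta$ for which there is a Lipschitz map $c:E\times\R_+\times E\to E$ satisfying:
\begin{enumerate}
\item[($i$)] $t^*(y,\eta,0)=0$,
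\item[($ii$)] $\|c(y,\eta,u)-y\|\le6\eta$,
\item[($iii$)] $c(\cdot,\eta,u)$ is constant on the ball $B(y,t^*(y,\eta,u)/48)$.
\end{enumerate}
\end{thm}

When building a chart, we may let $u$ and $g$ range in any metric space $U\sim E$, and any point of $U$ may play the role of $0$. For $\varrho>1$, let
\[ N_\varrho=\Big\{w\in B^{\Z}:\sum\nolimits_j\varrho^{-j}\|w_j\|<\infty\Big\} \]
with the metric $\sum_j\varrho^{-j}\|\Delta w_j\|$. Rescaling Theorem \ref{thm:ball} gives equivalences $\varrho^{-j}B\times E\sim E$ that preserve the origins and have the same constants. Their $\ell_1$-sum shows that $N_\varrho\times E\sim E$.

We will use twice the following remark.
\begin{enumerate}
\item[(G)] Suppose that a map, one of whose variables is $r\ge0$, differs from a Lipschitz map by at most $Cr$. If it is Lipschitz on the sets $\{\varrho^{-j-1}\le r\le\varrho^{-j+1}\}$, uniformly in $j$, then it is Lipschitz.
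\end{enumerate}
Indeed, two points that lie in no common such set satisfy $r+r'\le C_\varrho|\Delta r|$.

\begin{lem}\label{lem:chart}
Let $Z$ be $\R$ or a space isomorphic to $E$. The balls $rB_Z$, $r\ge0$, have a chart $(f,g)$ of size $r$ with $\|f(r,u)-f(r',u)\|\le2|\Delta r|$. In particular, the intervals $[a,b]$, $a\le b$, have a chart of size $b-a$.
\end{lem}

\begin{proof}
Radial normalization of an isomorphism $E\to Z\oplus_\infty E$ gives a Lipschitz isomorphism $(J_0,J_1):B\to B_Z\times B$. Let $\sigma_\theta$ be the radial normalization of the rotation of $E\oplus_\infty E$ by the angle $\pi\theta/2$, so that $\sigma_1(a,b)=(b,-a)$. Define bijections $B^2\to B_Z\times B^2$ by
\[ H_0(a,b)=(J_0a,J_1a,b),\qquad H_\theta=(\Id\times\sigma_{-\theta})\circ H_0\circ\sigma_\theta\quad(0\le\theta\le1). \]
They and their inverses are Lipschitz jointly with $\theta$, and $H_1(a,b)=(J_0b,a,J_1b)$.

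We work on $N_\varrho\times E$ and leave the factor $E$ untouched. For $r=\varrho^{-j-\theta}$ and $w\in N_\varrho$, put
\[ (\omega,g_j,g_{j+1})=H_\theta(w_j,w_{j+1}),\qquad f=r\omega, \]
and $g_i=w_i$ for the other $i$. The definitions agree when $r$ is a power of $\varrho$. For $r=0$, put $f=0$ and $g=w$. The distance from $(f,g)$ to $(0,w)$ is at most $Cr$, so scale invariance and (G) show that this is a chart.

For fixed $w$, the Lipschitz constant of $r\mapsto r\omega$ is at most $1+C_Z/\log\varrho$, where $C_Z$ does not depend on $\varrho$. It remains to take $\varrho$ large.
\end{proof}

The next lemma encodes the position of $y$ by a bounded vector that can be decoded in a stable way. The encoding by random sets is in the spirit of the embeddings of truncated $L_1$-metrics in \cite{MN}. The decoding combines Topkis's monotonicity argument \cite{Topkis} with the link between order preservation and $L_1$-estimates found by Crandall and Tartar \cite{CT}.

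\begin{lem}\label{lem:code}
There are $\varepsilon\in(0,1/3)$ and Lipschitz maps $\psi:E\to B$ and $\kappa:E\times B\to E$ such that:
\begin{enumerate}
\item[($i$)] $\|\psi(y)\|=1/2$, $\|\kappa(y,w)-y\|\le1$, and $\kappa(\cdot,w)$ is $1$-Lipschitz,
\item[($ii$)] if $\|w-\psi(y)\|\le\varepsilon$, then $\kappa(\cdot,w)$ is constant on $B(y,2/3)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\beta=1/200$. Divide the $i$th coordinate axis, $i\ge1$, into cells of length $\beta2^{-i}$, with $0$ as an endpoint. For a set $A$ of cells, let $|A|$ be its total length. If $|A|<\infty$, let $\Sigma(A)\in E$ be the sum of its cells, viewed as vectors pointing away from $0$. For a cell $I$ on the $i$th axis, let $p_I(y)$ be the length of the part of $I$ between $0$ and $y_i$. Put $A_y=\{I:p_I(y)>0\}$. Then
\[ \sum\nolimits_I|\Delta p_I|=\|\Delta y\|,\qquad\|\Sigma(A_y)-y\|=|A_y|-\sum\nolimits_Ip_I(y)\le\beta. \]

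Select each cell $I$ independently with probability $p_I(y)$. The selected set is almost surely finite, so its law $p(y)$ is a unit vector of the $\ell_1$-space over the finite sets of cells. We identify this space with $E$. Coupling gives $\|p(y)-p(y')\|\le2\|\Delta y\|$. We take $\psi=p/2$.

For $w\ge0$ in $E$, let $F_w(A)=\sum_{P\subset A}w_P$. With $s(A)=\sum_{I\notin A}p_I(y)$ we have
\[ 1-s(A)\le F_{p(y)}(A)\le e^{-s(A)}. \]
Suppose that $\|w-p(y)\|\le\beta$. Call $A$ admissible for $w$ if $F_w(A)\ge2/3$. For $\lambda\in[1/8,1/4]$, let $V_w(\lambda)$ be the maximum of $F_w(A)-\lambda|A|$ over the admissible sets. The set $A_y$ is admissible, and the maximum is attained by compactness and upper semicontinuity in the product topology. Choose a maximizer $A_\lambda(w)$. These definitions do not involve $y$.

An admissible set has $s\le1$, hence $e^{-s}\le1-s/2$. Comparing a maximizer $A$ with $A_y$, and using $|A_y\setminus A|\le s+\beta$, we get
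\[ s/2+\lambda\big(|A\setminus A_y|-s-\beta\big)\le2\beta. \]
Thus $s\le12\beta$ and $|A\setminus A_y|\le24\beta$, so that $\|\Sigma(A)-y\|\le38\beta<1/3$.

Now let $0\le w\le w'$ both lie in $B(p(y),\beta)$, let $\lambda>\lambda'$, and write $A=A_\lambda(w)$, $A'=A_{\lambda'}(w')$. Since $s(A\cap A')\le24\beta$, every set containing $A\cap A'$ is admissible for both $w$ and $w'$. By maximality,
\begin{align*}
\lambda|A\setminus A'|&\le F_w(A)-F_w(A\cap A')\\
&\le F_{w'}(A\cup A')-F_{w'}(A')\le\lambda'|A\setminus A'|.
\end{align*}
Hence $A\subset A'$. In particular $A_\lambda(w)$ is monotone in $\lambda$, and we may define
\[ b(w)=8\int_{1/8}^{1/4}\Sigma(A_\lambda(w))\,d\lambda\in B(y,1/3). \]
The convex function $V_w$ has the subgradient $-|A_\lambda(w)|$ at $\lambda$, and $0\le V_{w'}-V_w\le\|\Delta w\|$. The inclusions therefore give
\begin{align*}
\|\Delta b\|&\le8\int_{1/8}^{1/4}\big(|A_\lambda(w')|-|A_\lambda(w)|\big)\,d\lambda\\
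&=8(V_{w'}-V_w)(\tfrac18)-8(V_{w'}-V_w)(\tfrac14)\le8\|\Delta w\|.
\end{align*}
Extend $b$ by $b(w)=b(w^+)$. Comparing two positive vectors with their maximum, we see that $b$ is $8$-Lipschitz on each ball $B(p(y),\beta/2)$.

Let $\rho:E\to[0,1]$ be Lipschitz, equal to $1$ within distance $\beta/8$ of $p(E)$, and equal to $0$ beyond distance $\beta/4$. With $b=b(2w)$ and $\rho=\rho(2w)$, put
\[ \kappa(y,w)=b+\Big(1-\frac\rho{\|y-b\|}\Big)^+(y-b), \]
and $\kappa(y,w)=y$ if $\rho=0$. This moves $y$ by at most $\rho$. The map $x\mapsto(1-\rho/\|x\|)^+x$ is $1$-Lipschitz in $\rho$ and in $x$. Indeed, for $\|x\|\ge\|x'\|>\rho$ its increment has norm at most
\[ \Big(1-\frac\rho{\|x\|}\Big)\|\Delta x\|+\frac\rho{\|x\|}\big(\|x\|-\|x'\|\big)\le\|\Delta x\|, \]
and the other cases are immediate. So $\kappa$ is locally Lipschitz with a fixed constant, hence Lipschitz, and ($i$) holds. For ($ii$) take $\varepsilon=\beta/16$. Then $\rho=1$, and $\kappa(\cdot,w)=b$ on $B(b,1)\supset B(y,2/3)$.
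\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gate}]
Put $r_j=4^{-j}$ and $\theta(s)=\min\{1,(2s-1)^+\}$. We let $u=(w,u_0)$ range in $N_4\times E$.

\emph{The map $c$.} For $j\in\Z$, let
\[ \kappa_j(y)=y+\theta(2\eta/r_j)\big(r_j\kappa(y/r_j,w_j)-y\big). \]
This is a $1$-Lipschitz map that moves points by at most $r_j$. It is the identity if $r_j\ge4\eta$. Define
\[ c(y,\eta,u)=\lim_n\,\kappa_{-n}\circ\kappa_{-n+1}\circ\dots\circ\kappa_n(y). \]
The limit exists, is $1$-Lipschitz in $y$, and satisfies ($ii$). A change of $w_j$ moves it by at most $Cr_j\|\Delta w_j\|$. It is $4$-Lipschitz in $\eta$, since $\kappa_j$ varies only for $\eta\in[r_j/4,r_j/2]$.

Write $\psi_j=\psi(y/r_j)$. The maps $\kappa_i$, $i>j$, together move points by at most $r_j/3$. So Lemma \ref{lem:code} shows that
\begin{equation}\label{eq:flat}
r_j\le2\eta,\ \ \|w_j-\psi_j\|\le\varepsilon\quad\Longrightarrow\quad c(\cdot,\eta,u)\text{ is constant on }B(y,r_j/3).
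\end{equation}

\emph{A radius of constancy.} Let $d_j\in[0,1]$ be the least $d\ge0$ such that $w_j\in\psi_j+d(B-\psi_j)$. Since $\|\psi_j\|=1/2$, it is a Lipschitz function of $(\psi_j,w_j)$, and $\|w_j-\psi_j\|\le2d_j$. Fix a decreasing bi-Lipschitz bijection $e:[0,1]\to[1,17]$ with $e(\varepsilon/2)=2$, and put
\begin{gather*}
m_j=\sup_{i<j}\,\theta(\eta/r_i)\,r_i\,(e(d_i)-2)^+,\qquad R_j=r_je(d_j)+22(m_j-r_j)^+,\\
R=\min\{\eta,\inf\nolimits_jR_j\}.
\end{gather*}
The functions $r_je(d_j)$, $m_j$ and $R_j$ are Lipschitz in $(y,\eta,w)$, uniformly in $j$. So $R$ is Lipschitz.

Let $0<t\le\eta$ and $r_J\le t\le r_{J-1}$. Clearly $R_j\ge t$ for $j<J$. We claim that
\begin{equation}\label{eq:two}
R_{J+1}\ge t\quad\Longrightarrow\quad m_{J+2}\ge r_{J+1}\ \text{ and }\ R_j\ge t\text{ for all }j\ge J+2.
\end{equation}
Indeed, either $m_{J+1}\ge r_{J+1}$ or $e(d_{J+1})\ge4$, and each gives $m_{J+2}\ge r_{J+1}$. For $j\ge J+2$ we then have $R_j\ge22\cdot\frac34r_{J+1}\ge t$.

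If $R>0$, apply this with $t=R$. As $m_{J+2}>0$, there is $i\le J+1$ with $r_i<2\eta$ and $d_i<\varepsilon/2$. By \eqref{eq:flat}, the map $c(\cdot,\eta,u)$ is constant on $B(y,R/48)$. For $w=0$ every $d_i$ equals $1/3$, so in that case $R=0$.

\emph{The sets $\{R\ge t\}$.} For $0\le t\le\eta$, define $\phi_j\in[e^{-1}(16),1]$ by letting $e(\phi_j)$ be the point of $[1,16]$ nearest to $(t-22(m_j-r_j)^+)/r_j$. It depends on $w$ only through the coordinates $w_i$, $i<j$.

For $t>0$ and $J$ as above, \eqref{eq:two} shows that $R\ge t$ if and only if $d_J\le\phi_J$ and $d_{J+1}\le\phi_{J+1}$. In that case all other $\phi_j$ equal $1$. Consequently the recursion
\[ w_j=\psi_j+\phi_j(\bar w_j-\psi_j) \]
defines a bijection $\bar w\mapsto w$ from $N_4$ onto $\{w:R(y,\eta,w)\ge t\}$ that changes only the coordinates $J$ and $J+1$. For $t=0$ it is the identity.

This bijection moves points by at most $4t$. For $t\in[r_{J+1},r_{J-1}]$ it changes at most three coordinates, and the functions $r_j\psi_j$ and $r_j\phi_j$ are uniformly Lipschitz. By (G), the bijection and its inverse are Lipschitz jointly with $(y,\eta,t)$.

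\emph{The chart.} Apply the chart of Lemma \ref{lem:chart} for the interval $[0,R(y,\eta,w)]$ to $u_0$. This gives $t^*\le R$ and a remainder $g_0$. Let $\bar w$ correspond to $w$ for $t=t^*$, and put $g=(\bar w,g_0)$. By the previous step, this is a chart of size $\eta$ for $[0,\eta]$. Properties ($i$) and ($iii$) follow from $t^*\le R$.
\end{proof}

\section{Spaces Lipschitz isomorphic to $\ell_1$}\label{sec:main}

We come to the main result and its consequences.

\begin{thm}\label{thm:main}
For an infinite-dimensional Banach space $X$, the following are equivalent:
\begin{enumerate}
\item[(a)] $X$ is Lipschitz isomorphic to $\ell_1$,
\item[(b)] $\Id_X$ factors through $\ell_1$ by Lipschitz maps,
\item[(c)] $X$ is linearly isomorphic to a locally complemented subspace of $\ell_1$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:main}
The kernel of a quotient map $\ell_1\to L_1$ is Lipschitz isomorphic to $\ell_1$ and is not complemented in its bidual. Neither $\ell_1$ nor $L_1$ is determined by its Lipschitz structure. There are continuum many mutually nonisomorphic Banach spaces Lipschitz isomorphic to $\ell_1$.
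\end{cor}

For the next two propositions, $X$ is a subspace of $E$ and $\Id-S$ is a retraction onto $X$, where $S$ is $L$-Lipschitz and $L\ge1$. With $q(z)=\dist(z,X)$ we have
\[ \|S(z)\|\le Lq(z),\qquad q(z+\theta S(z))=|1+\theta|\,q(z). \]
Put $\Lambda=2L+2$ and $K=M^2$, where $M$ is sufficiently large in terms of $L$. The symbol $\lesssim$ hides constants that depend only on $L$, while $C_M$ denotes constants that may also depend on $M$ and $X$.

Let $\Omega=\{(y,r)\in E\times\R_+:q(y)\le r\}$. For $\alpha\in\{0,1\}$, $y\in E$ and $r\ge0$, let $D_\alpha(y,r)$ be the set of $(z,h)\in E\times\R_+$ such that
\[ q(z)\le\alpha h+(1-\alpha)r,\qquad\|z-y\|+Kh\le\Lambda r. \]
Finally, put $\widetilde D_\alpha(y,r)=\{(z,h,t):(z,h)\in D_\alpha(y,r),\ 0\le t\le h\}$. We will parametrize these sets so that $z$ is almost insensitive to $y$ wherever $t>0$. This is what allows us to iterate without accumulating constants.

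\begin{prop}\label{prop:step}
The sets $\widetilde D_\alpha(y,r)$, $(y,r)\in\Omega$, have a chart $((z,h,t),g)$ of size $r$ such that $t=0$ when $u=0$, and
\begin{equation}\label{eq:A}
\|\Delta z\|+M(|\Delta h|+|\Delta t|)\lesssim\|\Delta y\|+|\Delta r|+C_M\|\Delta u\|.
\end{equation}
Moreover, if $\|\Delta y\|\le M\max\{t,t'\}/96$, then
\begin{equation}\label{eq:B}
\|\Delta z\|\lesssim\|\Delta y\|/M+|\Delta r|+C_M\|\Delta u\|.
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: a radial parametrization.} Let $Z$ be $E\times\R$ with the norm
\[ |(a,b)|=\|a\|+K|b|+\alpha Kq(a). \]
Suppose that $r>0$ and $q(y)\le2r$. Put $e=S(y)/r$, so that $\|e\|\le2L$. Then
\[ D_\alpha(y,r)=(y-S(y),r/K)+rG_e, \]
where $G_e$ is the convex set of all $(a,b)$ with
\[ \|a-e\|+Kb\le2L+1,\qquad Kb\ge-1,\qquad q(a)\le\alpha(b+1/K)+1-\alpha. \]
We have $B_Z\subset G_e\subset(8L+5)B_Z$. The first constraint holds at the origin with slack at least $1$, so $G_e\subset(1+\|\Delta e\|)G_{e'}$. Hence the Minkowski functionals satisfy $|\gamma_e(v)-\gamma_{e'}(v)|\le\|\Delta e\|\,|v|$. Also $\min\{r,r'\}\|\Delta e\|\lesssim\|\Delta y\|+|\Delta r|$. Define
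\[ \pi(y,r,v)=(y-S(y),r/K)+\frac{|v|}{\gamma_e(v)}\,v,\qquad v\in rB_Z, \]
and $\pi(y,0,0)=(y,0)$ for $y\in X$. Then $\pi(y,r,\cdot)$ is a bijection of $rB_Z$ onto $D_\alpha(y,r)$. By \eqref{eq:quot}, and because $y-S(y)\in X$,
\begin{equation}\label{eq:pi}
|\Delta\pi|\lesssim\|\Delta y\|+|\Delta r|+|\Delta v|,\qquad|\Delta v|\lesssim\|\Delta y\|+|\Delta r|+|\Delta\pi|.
\end{equation}

\emph{Step 2: replacing $y$ by its approximation.} Identify $E$ with $E\times E$, and write $u=(u_1,u_2)$. Lemma \ref{lem:chart} turns $(r,u_1)$ into $v\in rB_Z$ and a remainder $g_1$, with $|\Delta v|\le2|\Delta r|+C_M\|\Delta u\|$. For $(y,r)\in\Omega$, consider the equations
\[ \hat y=c(y,Mh_0,u_2),\qquad(z_0,h_0)=\pi(\hat y,r,v). \]
If $h_0\in[0,\Lambda r/K]$, then $\|\hat y-y\|\le6\Lambda r/M\le r$, so $\pi$ is defined. The resulting self-map of this interval has Lipschitz constant $\lesssim M/K$. Hence there is a unique solution. Put $t_0=t^*(y,Mh_0,u_2)/M\in[0,h_0]$, let $g_2$ be the corresponding remainder from Theorem \ref{thm:gate}, and let $g=(g_1,g_2)$. Then $\|g-u\|\le C_Mr$.

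By \eqref{eq:pi} and Theorem \ref{thm:gate},
\begin{align}
\|\Delta z_0\|+K|\Delta h_0|&\lesssim\|\Delta\hat y\|+|\Delta r|+C_M\|\Delta u\|,\label{eq:z0}\\
\|\Delta\hat y\|+M|\Delta t_0|&\lesssim\|\Delta y\|+M|\Delta h_0|+\|\Delta u\|.\notag
\end{align}
With $d=\|\Delta y\|+|\Delta r|+C_M\|\Delta u\|$, these inequalities give
\begin{equation}\label{eq:d}
\|\Delta\hat y\|+\|\Delta z_0\|+K|\Delta h_0|+M|\Delta t_0|\lesssim d.
\end{equation}
If $\|\Delta y\|\le Mt_0/48$, then $\hat y=c(y',Mh_0,u_2)$, so $\|\Delta\hat y\|\lesssim M|\Delta h_0|+\|\Delta u\|$. In that case \eqref{eq:z0} and \eqref{eq:d} yield
\begin{equation}\label{eq:forget}
\|\Delta z_0\|\lesssim\|\Delta y\|/M+|\Delta r|+C_M\|\Delta u\|.
\end{equation}

The vector $u_2$ can be recovered from $(y,Mh_0,Mt_0,g_2)$. So $\hat y=\Xi(y,g_2,h_0,t_0)$ for a map $\Xi$ defined whenever $0\le t_0\le h_0$, and
\begin{equation}\label{eq:Xi}
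\|\Xi-y\|\le6Mh_0,\qquad\|\Delta\Xi\|\lesssim\|\Delta y\|+\|\Delta g_2\|+M(|\Delta h_0|+|\Delta t_0|).
\end{equation}
Next, $v$ is recovered by inverting $\pi$, and $u_1$ from $(r,v,g_1)$. It follows that $(y,r,u)\mapsto(y,r,z_0,h_0,t_0,g)$ is a Lipschitz isomorphism of $\Omega\times E$ onto the set described by
\begin{equation}\label{eq:twisted}
(z_0,h_0,t_0)\in\widetilde D_\alpha\big(\Xi(y,g_2,h_0,t_0),r\big).
\end{equation}

\emph{Step 3: correcting the boundary.} It remains to replace $\Xi$ by $y$ in \eqref{eq:twisted}. Let
\[ P=\{p=(z,h,t):\alpha q(z)\le h,\ 0\le t\le h\},\qquad\xi(p)=(\alpha S(z),h,t). \]
Then $\|\xi(p)\|\lesssim h$ on $P$. Given $p\in P$ with $h>0$, and $y,\hat y$ with $\|\hat y-y\|\le6Mh$, consider the equation
\begin{equation}\label{eq:delta}
K\delta=\|z-\hat y\|-\|z+\alpha(\delta/h)S(z)-y\|.
\end{equation}
Its right side is $L$-Lipschitz in $\delta$. So there is a unique solution, and $|\delta|\le12h/M$. For $h=0$ put $\delta=0$. Define $\Theta(p,y,\hat y)=(\delta/h)\xi(p)$. By \eqref{eq:quot} and \eqref{eq:delta},
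\begin{gather*}
\|\Delta\Theta\|\lesssim|\Delta\delta|+\|\Delta p\|/M,\\
K|\Delta\delta|\le2\|\Delta p\|+\|\Delta y\|+\|\Delta\hat y\|+\|\Delta\Theta\|.
\end{gather*}
Therefore
\begin{equation}\label{eq:Theta}
\|\Delta\Theta\|\lesssim\|\Delta p\|/M+(\|\Delta y\|+\|\Delta\hat y\|)/K.
\end{equation}

For fixed $(y,g_2)$, put $\Psi(p)=p+\Theta(p,y,\Xi(y,g_2,h,t))$. By \eqref{eq:Xi} and \eqref{eq:Theta}, the map $\Psi-\Id$ has Lipschitz constant $\lesssim1/M$. So $\Psi$ is injective, and both $\Psi$ and its inverse are Lipschitz jointly with $(y,g_2)$.

We check that $\Psi(P)=P$. For $|\theta|\le12/M$, the map $\Id+\theta\xi$ is a bijection of $E\times\R^2$ that multiplies $\alpha q(z)$, $h$ and $t$ by $1+\theta$. It thus maps $P$ onto $P$, and $\Psi(P)\subset P$. Points with $h=0$ are fixed by $\Psi$. For any other $p\in P$, let $p_\theta=(\Id+\theta\xi)^{-1}p$. The value of $\delta/h$ at $p_\theta$ is a continuous self-map of $[-12/M,12/M]$, and at a fixed point we have $\Psi(p_\theta)=p$.

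Now define $(z,h,t)=\Psi(z_0,h_0,t_0)$. Equation \eqref{eq:delta} says that
\[ \|z-y\|+Kh=\|z_0-\hat y\|+Kh_0, \]
and $z=z_0$ if $\alpha=0$. So $\Psi$ carries the set \eqref{eq:twisted} onto $\widetilde D_\alpha(y,r)$, and we have a chart. By \eqref{eq:d} and \eqref{eq:Theta}, the correction satisfies $\|\Delta\Theta\|\lesssim d/M$. Since $t\le2t_0$, we obtain \eqref{eq:A} and \eqref{eq:B} from \eqref{eq:d} and \eqref{eq:forget}. Finally, $u=0$ gives $t_0=0$ and hence $t=0$.
\end{proof}

\begin{prop}\label{prop:factor}
$X\times E\sim E$.
\end{prop}

\begin{proof}
Let $\Omega_0=\{(z,\tau,t):q(z)\le\tau,\ 0\le t\le\tau\}$, and on this set put
\[ Y(z,\tau,t)=z-(1-t/\tau)S(z). \]
Then $q(Y)\le t$, and $Y$ has Lipschitz constant $\lesssim1$ by \eqref{eq:quot}.

Let $\Gamma$ be the set of sequences $s_k=(z_k,\tau_k,t_k,h_k)$, $k\ge0$, with $(z_k,\tau_k,t_k)\in\Omega_0$ and $\tau_k=0$ for large $k$, that satisfy
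\begin{gather}
\|z_{k+1}-y_k\|+K\tau_{k+1}\le\Lambda t_k,\qquad\text{where }y_k=Y(z_k,\tau_k,t_k),\label{eq:fw}\\
\|z_k-z_{k+1}\|+Kh_k\le\Lambda\tau_k,\qquad\tau_{k+1}\le h_k.\label{eq:bw}
\end{gather}
Along such a sequence $\tau_{k+1}\le t_k/2\le\tau_k/2$. The points $z_k$ are eventually equal to some $x\in X$, and $\|z_k-x\|\le2\Lambda\tau_k$.

Fix $(z_k,\tau_k)$ and $(z_{k+1},\tau_{k+1})$ in $\Omega$. The function
\[ t\longmapsto\Lambda t-\|z_{k+1}-Y(z_k,\tau_k,\min\{t,\tau_k\})\|-K\tau_{k+1} \]
is nonpositive at $0$, increases at rate at least $\Lambda-L$, and is Lipschitz in all its variables. So the values $t_k\in[0,\tau_k]$ allowed by \eqref{eq:fw} form an interval with Lipschitz endpoints. The same holds for the values $h_k$ allowed by \eqref{eq:bw}. Both intervals lie in $[0,\tau_k]$, and each is nonempty exactly when
\[ \|z_k-z_{k+1}\|+K\tau_{k+1}\le\Lambda\tau_k. \]

Let $W$ be the space of finitely supported sequences in $E\times E$. We parametrize $\Gamma\times W$ in two ways. In both, step $k$ applies two charts to an input $(u_k,v_k)$, and $g_k$ denotes the pair of remainders. These charts have size at most $\tau_k$, so that
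\begin{equation}\label{eq:rem}
\|g_k-(u_k,v_k)\|\le C_M\tau_k.
\end{equation}

\emph{From the initial point.} Take $(z_0,\tau_0,t_0)\in\Omega_0$ and $(u,v)\in W$. Recursively, let
\[ (z_{k+1},\tau_{k+1},t_{k+1})\in\widetilde D_1(y_k,t_k) \]
be the point given by $u_k$ in Proposition \ref{prop:step}. Let $h_k$ be the point of its interval given by $v_k$ in Lemma \ref{lem:chart}. If $u_k=0$, then $t_{k+1}=0$ and $\tau_{k+2}=0$. So $s\in\Gamma$, and $g\in W$ by \eqref{eq:rem}. Every step is invertible, and \eqref{eq:rem} also shows that $(u,v)$ has finite support when $g$ does. We obtain a bijection $\Omega_0\times W\to\Gamma\times W$.

\emph{From the limit.} Take $(x,\tau_0)\in X\times\R_+$ and $(u,v)\in W$. We look for an element of $\Gamma$ with limit $x$ and the given $\tau_0$ such that
\begin{equation}\label{eq:system}
(z_k,h_k,\tau_{k+1})\in\widetilde D_0(z_{k+1},\tau_k)\text{ is the point given by }u_k,
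\end{equation}
and $t_k$ is the point of its interval given by $v_k$. Choose $N$ with $u_{N-1}=0$. Then necessarily $\tau_k=0$ and $z_k=x$ for $k\ge N$.

Extend the components of the chart to all $(y,r)\in E\times\R_+$ by first replacing $y$ with $Y(y,\max\{q(y),r\},r)$. The estimate \eqref{eq:A} remains valid. Now \eqref{eq:system} is a fixed point equation for $(z_0,\dots,z_{N-1},\tau_1,\dots,\tau_{N-1})$. Use the metric
\[ \max_k\,\max\big\{M^{(k-1)/2}\|\Delta z_k\|,\ M^{k/2}|\Delta\tau_k|\big\}. \]
If two arguments are at distance $\epsilon$, then by \eqref{eq:A} their images satisfy $\|\Delta z_k\|+M|\Delta\tau_{k+1}|\lesssim M^{-k/2}\epsilon$. So the map has Lipschitz constant $\lesssim M^{-1/2}$, and has a unique fixed point. There $q(z_{k+1})\le\tau_{k+1}\le\tau_k$, so the extension is not used. Conversely, $(s,g)$ determines $(x,\tau_0,u,v)$. We obtain a bijection $X\times\R_+\times W\to\Gamma\times W$.

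\emph{Comparison of distances.} For two points of $\Gamma\times W$, put $\bar\tau_k=\max\{\tau_k,\tau'_k\}$, $\zeta_k=\|\Delta z_k\|$ and
\[ \mathcal D=\|\Delta g\|+\inf_{n\ge0}\Big(\bar\tau_n+\sum_{k\le n}\|\Delta s_k\|\Big). \]
Let $\delta$ be the distance between their parameters in either parametrization. We claim that $\delta\le C_M\mathcal D$ and $\mathcal D\le C_M\delta$.

Fix $n$. For $k<n$, the input $(u_k,v_k)$ is a Lipschitz function of $(s_k,s_{k+1},g_k)$. For $k\ge n$, use \eqref{eq:rem} and $\sum_{k\ge n}\bar\tau_k\le2\bar\tau_n$. Also $\|\Delta x\|\le\zeta_n+4\Lambda\bar\tau_n$. This proves $\delta\le C_M\mathcal D$.

For the converse, put $\sigma_k=|\Delta\tau_k|+|\Delta t_k|$ in the first parametrization, and $\sigma_k=|\Delta\tau_k|$ in the second. It suffices to find $n$ with
\begin{equation}\label{eq:goal}
\bar\tau_n+\sum_{k\le n}(\zeta_k+\sigma_k)\le C_M\delta.
\end{equation}
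Indeed, the other outputs of the steps $k<n$ are then controlled because the charts are Lipschitz. The later remainders are controlled by \eqref{eq:rem}, and $|\Delta t_n|,|\Delta h_n|\le\bar\tau_n$.

In the first parametrization, let $e_k=\zeta_k+\sqrt M\sigma_k$. Since $\|\Delta y_k\|+|\Delta t_k|\lesssim\zeta_k+\sigma_k$, the estimate \eqref{eq:A} gives $e_{k+1}\lesssim e_k+C_M\|\Delta u_k\|$ for all $k$. Call $k$ good if $\|\Delta y_k\|\le M\max\{t_{k+1},t'_{k+1}\}/96$. For good $k$ we may also use \eqref{eq:B}, and get $e_{k+1}\lesssim e_k/\sqrt M+C_M\|\Delta u_k\|$. Hence
\[ e_{k+1}\le\tfrac12e_k+C_M\|\Delta u_k\|. \]
If every index is good, \eqref{eq:goal} holds for large $n$. Otherwise, let $j$ be the first index that is not good. Then $\sum_{k\le j+2}e_k\le C_M\delta$, and
\[ \bar\tau_{j+2}\le\max\{t_{j+1},t'_{j+1}\}\le96\|\Delta y_j\|/M\le C_M\delta. \]
So \eqref{eq:goal} holds with $n=j+2$.

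In the second parametrization, let $n$ be the first index with $\bar\tau_n\le\|\Delta x\|$. We have $\zeta_k\le\|\Delta x\|+4\Lambda\bar\tau_k$ for every $k$. Thus $\zeta_n\lesssim\delta$, and for $k+1<n$,
\[ \zeta_{k+1}\le(1+4\Lambda)\bar\tau_{k+1}\le M\bar\tau_{k+1}/96. \]
So \eqref{eq:B} applies to the steps $k<n-1$ of \eqref{eq:system}, while \eqref{eq:A} applies to every step. Summing over $k<n$, we find that $\zeta=\sum_{k\le n}\zeta_k$ and $\sigma=\sum_{k\le n}\sigma_k$ satisfy
\[ \zeta\lesssim\zeta/M+\sigma+C_M\delta,\qquad\sigma\lesssim(\zeta+\sigma)/M+C_M\delta. \]
For large $M$ this gives \eqref{eq:goal}, and the claim is proved.

By the claim, the composite bijection $\Omega_0\times W\to X\times\R_+\times W$ is bi-Lipschitz. Passing to completions gives $\Omega_0\times E\sim X\times\R_+\times E$. The map $(z,\tau,t)\mapsto(z,t,\tau-\max\{q(z),t\})$ shows that $\Omega_0\sim E\times\R_+^2$. Lemma \ref{lem:half} removes the half-lines.
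\end{proof}

All the ingredients are now in place.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Clearly (a) implies (b), and (b) implies (c) by Theorem \ref{thm:retract}(a). Assume (c). Theorem \ref{thm:retract}(b) and Proposition \ref{prop:factor} give $X\times\ell_1\sim\ell_1$. Every infinite-dimensional subspace of $\ell_1$ contains a complemented copy of $\ell_1$ \cite{Pel}. So $X$ is linearly isomorphic to $X\oplus\ell_1$, and (a) follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
We use three known facts. The dual of an $\mathcal L_1$-space is injective, and every infinite-dimensional $\mathcal L_1$-space contains a complemented copy of $\ell_1$ \cite{LT}. There are continuum many mutually nonisomorphic separable $\mathcal L_1$-spaces \cite{JL}.

Let $V$ be a separable infinite-dimensional $\mathcal L_1$-space not isomorphic to $\ell_1$, and let $X_V$ be the kernel of a quotient map $\ell_1\to V$. Then $X_V^\perp\cong V^*$ is complemented in $\ell_\infty$, so $X_V$ is locally complemented. If $X_V$ were complemented in its bidual, it would be complemented in $\ell_1$, and $V$ would be isomorphic to $\ell_1$ by \cite{Pel}. So $X_V$ is not complemented in its bidual. In particular it is infinite-dimensional, and $X_V\sim\ell_1$ by Theorem \ref{thm:main}.

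For $V=L_1$ this is the first assertion. It also gives $L_1\sim L_1\oplus\ell_1\sim L_1\oplus X_{L_1}$. Since $\ell_1$ and $L_1$ are complemented in their biduals, the second assertion follows.

Finally, $X_V$ determines $V$, as was observed by Lindenstrauss \cite{L70}. Indeed, let $T:X_V\to X_{V'}$ be an isomorphism. Both $T$ and $T^{-1}$ extend to operators on $\ell_1$, because the kernels are locally complemented and $\ell_1$ is a dual space. The associated shears of $\ell_1\oplus\ell_1$ carry $X_V\oplus0$ and $0\oplus X_{V'}$ onto the graph of $T$. Taking quotients gives $V\oplus\ell_1\cong\ell_1\oplus V'$, that is, $V\cong V'$.
\end{proof}

\end{document}
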